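\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Sharp boundary regularity of holomorphic mappings between strictly pseudoconvex domains of class $C^2$ and below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small Abstract. We prove that a proper holomorphic mapping between strictly pseudoconvex domains with $C^2$ boundaries is of class $C^{3/2}$ up to the boundary, and that this is optimal. For boundaries of class $C^{1,\alpha}$, $1/2<\alpha\le 1$, the optimal class is $C^{\alpha+1/2}$.}

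\medskip

MSC: 32H40, 32H35, 32T15.

Key words: strictly pseudoconvex domain, proper holomorphic mapping, H\"older class, branch locus.

\section{Introduction}

This paper determines the boundary regularity of proper holomorphic mappings between strictly pseudoconvex domains of class $C^2$. Throughout, $n\ge2$. Our main result is the following.

\begin{thm}\label{T1}
Let $f:\Omega_1\to\Omega_2$ be a proper holomorphic mapping of bounded strictly pseudoconvex domains in $\C^n$ with $C^2$ boundaries. Then $f\in C^{3/2}(\overline\Omega_1)$, the Jacobian of $f$ has no zeros on $\overline\Omega_1$, and uniformly on $\overline\Omega_1$
$$|df(z)-df(z')|=o(|z-z'|^{1/2}).$$
This is optimal: for every positive function $\omega(t)=o(t^{1/2})$, $t\to0$, there is a biholomorphism of such a domain onto a ball for which $|df(z)-df(z')|$ is not $O(\omega(|z-z'|))$.
\end{thm}

The proof also works below $C^2$. A domain is called strictly pseudoconvex of class $C^{1,\alpha}$ if it has a strictly plurisubharmonic defining function of this class (see Section 2.1).

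\begin{thm}\label{T2}
Let $0<\alpha\le1$ and let $\Omega_1,\Omega_2\subset\C^n$ be strictly pseudoconvex domains of class $C^{1,\alpha}$. If $\alpha\le1/2$, assume moreover that $\Omega_2$ is strictly pseudoconvex of class $C^{1,1}$. Then every proper holomorphic mapping $f:\Omega_1\to\Omega_2$ is locally biholomorphic, and
\begin{equation}\label{main}
|D^2f(z)|\le C\dist(z,b\Omega_1)^{\alpha-3/2}.
\end{equation}
Hence $f\in C^{\alpha+1/2}(\overline\Omega_1)$ if $\alpha\ne1/2$. For $\alpha>1/2$ the Jacobian has no zeros on $\overline\Omega_1$. The exponent is optimal for every $\alpha$, and for $\alpha=1/2$ the mapping need not belong to $C^1(\overline\Omega_1)$, even if $\Omega_2$ is a ball.
\end{thm}

Thus, for $1<s\le 2$, all biholomorphisms between strictly pseudoconvex domains of class $C^s$ extend to $C^1$ diffeomorphisms of the closures if and only if $s>3/2$. We do not settle the case where $\alpha\le1/2$ and both domains are only of class $C^{1,\alpha}$.

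For $C^\infty$ boundaries, smooth extension of biholomorphisms is the theorem of Ch.~Fefferman \cite{F}. Boundaries of class $C^s$, $s>2$, were treated by S.~Pinchuk and S.~Khasanov \cite{PK}, who obtained every exponent below $s-1$; see also L.~Lempert \cite{L}. Yu.~Khurumov \cite{K} reduced the loss to $1/2$. For $C^2$ boundaries, the classical exponent $1/2$ is due to G.~Henkin \cite{H} and S.~Pinchuk \cite{P1}. A.~Sukhov obtained every exponent below $1$, first when $b\Omega_1$ is of class $C^{2+\eps}$ \cite{S1}, and then for two $C^2$ boundaries \cite{S2}. As far as I know this is the best result proved so far; it does not give Lipschitz continuity. Sukhov reports that Khurumov announced the loss of $1/2$ for $C^2$ boundaries as well, but that no detailed proof is available. Theorem \ref{T1} proves that announcement, endpoint included. The absence of branching in the $C^2$ case is a theorem of Pinchuk \cite{P2}, proved by scaling. We give a different argument, which applies to the domains of Theorem \ref{T2}.

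As in \cite{NWY,PK,S1}, we use the fact that $df$ asymptotically respects the complex tangent hyperplanes. We measure the defect by the distance from $\partial(\rho_2\circ f)$ to a real segment in the direction of $\partial\rho_1$, where $\rho_j$ defines $\Omega_j$. This distance is almost subharmonic \emph{in the coordinates of the target}, so a barrier gives its rate of decay. This controls the normal components of the second derivatives of $f$. The other components are recovered by integrating holomorphic vector fields, at the cost of exactly half a derivative. The last section contains the examples.

\section{Preliminaries}

We fix the notation and prove several general lemmas.

\subsection{Classes of domains and functions}

For noninteger $s$, $C^s(\overline\Omega)$ is the usual H\"older class. The class $C^{1,\alpha}$, $0<\alpha\le1$, consists of functions with $\alpha$-H\"older gradient. We write $a\lesssim b$ for $a\le Cb$, where $C$ may depend on the domains, the mapping and the exponents, and $a\asymp b$ for $a\lesssim b\lesssim a$. We abbreviate plurisubharmonic to psh, and regard $\partial\rho=(\rho_{z_1},\dots,\rho_{z_n})$ as a row vector.

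A bounded domain $\Omega\subset\C^n$ is \emph{strictly pseudoconvex of class $C^{1,\alpha}$} if $\Omega=\{\rho<0\}$, where $\rho$ is of class $C^{1,\alpha}$ near $\overline\Omega$, $d\rho\neq0$ on $b\Omega$, and $\rho-c|z|^2$ is psh in $\Omega$ for some $c>0$. A strictly pseudoconvex domain with $C^2$ boundary has such a function $\rho$ of class $C^2$. In this section $\Omega$ and $\rho$ are as in this definition, and
$$\delta(q)=\dist(q,b\Omega)\asymp-\rho(q),\qquad B_k(q)=B(q,2^{-k}\delta(q)).$$
We use the following classical facts.

(A) If $\nu$ is the inner unit normal at $q_0\in b\Omega$, then $\delta(q+t\nu)\asymp\delta(q)+t$ for $q\in\Omega$ near $q_0$ and small $t\ge0$. Suppose that $|\nabla h|\lesssim\delta^{\beta-1}$. Integration along such segments shows that $|h|\lesssim\delta^\beta$ if $\beta<0$, and that $h$ is bounded if $\beta>0$. This also holds for functions on a finite unbranched covering of $\Omega$. If $h$ is defined on $\Omega$ and $0<\beta<1$, then $|h(z)-h(z')|\lesssim|z-z'|^\beta$ (the Hardy--Littlewood lemma). Both power estimates hold with $o$ in place of $O$ if the hypothesis does.

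(B) A negative subharmonic function $v$ on $\Omega$ satisfies $-v\gtrsim\delta$. This is the Hopf lemma, which is valid for $C^{1,\alpha}$ boundaries \cite{W}.

(C) A proper holomorphic map $f$ between domains in $\C^n$ is a finite branched covering. It maps each component of the preimage of a ball properly onto this ball. Denote by $f_*v(q)$ the sum of the values of $v$ on $f^{-1}(q)$, with multiplicities. If $v$ is continuous and psh, then so are $f_*v$ and $q\mapsto\max_{f^{-1}(q)}v$. If $v$ is holomorphic, the symmetric polynomials in its values on $f^{-1}(q)$ are holomorphic in $q$.

\subsection{Complex discs}

The first lemma is the standard lower bound for the Kobayashi--Royden metric.

\begin{lemma}\label{disc}
If $h:\{|\tau|<R\}\to\Omega$ is holomorphic, then $|h'(0)|\lesssim\delta(h(0))^{1/2}/R$.
\end{lemma}

\proof The function $\rho\circ h-c|h-h(0)|^2$ is subharmonic and $\rho\circ h<0$. Hence for $r<R$ the mean of $c|h-h(0)|^2$ over $|\tau|=r$ is at most $-\rho(h(0))$. This mean is at least $cr^2|h'(0)|^2$. \qed

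The next lemma bounds a holomorphic vector field in terms of its normal component.

\begin{lemma}\label{flow}
Let $\pi:X\to\Omega$ be a finite unbranched holomorphic covering, $r=\rho\circ\pi$, and let $g:X\to\C^n$ be holomorphic. If $|(\partial\rho\circ\pi)\,g|\le K$ on $S=\{-2\eps\le r\le-\eps/2\}$, then $|g|\le CK\eps^{-1/2}$ on $\{r=-\eps\}$, where $C$ depends only on $\rho$.
\end{lemma}

\proof Let $r(p)=-\eps$, and let $\varphi(\tau)$ be the complex integral curve of the field $(d\pi)^{-1}g$ with $\varphi(0)=p$. As long as $\varphi$ stays in $S$, we have $|\nabla(r\circ\varphi)|\le2K$. Therefore, on any disc centered at $0$ of radius at most $\eps/(4K)$ where $\varphi$ is defined, $|r\circ\varphi+\eps|<\eps/2$. Since $S$ is compact, $\varphi$ continues to the whole disc $|\tau|<\eps/(4K)$. Apply Lemma \ref{disc} to $\pi\circ\varphi$, whose derivative at $0$ is $g(p)$. \qed

Over a branched covering we need a substitute for the Cauchy estimates.

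\begin{lemma}\label{osc}
Let $\pi$ be a proper holomorphic map of degree at most $N$ from a domain $U\subset\C^n$ onto a ball $B(q,2r)\subset\C^n$. Let $h$ be holomorphic on $U$. Suppose that $w-|h|^2$ is psh for a continuous function $w$ with $|w|\le\eta^2$. Then the oscillation of $h$ on every connected subset of $\pi^{-1}(B(q,r))$ is at most $C_N\eta$.
\end{lemma}

\proof Fix a unit vector $v$. The values $h_k(\tau)$ of $h$ on the fiber over $q+r\tau v$, $|\tau|<2$, are the roots of a monic polynomial $P(\cdot,\tau)$ with holomorphic coefficients. Outside a discrete set they are locally holomorphic. The functions $\sum|h_k|^2$ and $\pi_*w-\sum|h_k|^2$ are subharmonic in $\tau$. Testing their Laplacians against a cut-off function gives
$$\int_{|\tau|<3/2}\sum|h_k'|^2\,dA\lesssim\eta^2 .$$
So there is a circle $|\tau|=R\in(1,3/2)$, avoiding the discrete set, over which the roots describe at most $N$ closed curves of total length $O(\eta)$. Cover these curves by at most $N$ disjoint closed discs of radii $O(\eta)$, replacing any two discs that meet by a larger one. Let $K$ be the union of the discs.

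The number of zeros of $P(\zeta,\cdot)$ in $|\tau|\le R$ is locally constant for $\zeta$ in the connected set $\C\setminus K$, and it is zero for large $\zeta$. Hence all the $h_k(\tau)$ with $|\tau|\le R$ lie in $K$. By continuity, the number of them in each disc does not depend on $\tau$. Since $v$ is arbitrary, all values of $h$ on $\pi^{-1}(B(q,r))$ lie within $O(\eta)$ of $h(\pi^{-1}(q))$. This set has at most $N$ points, and the lemma follows. \qed

\subsection{Almost subharmonic functions}

Laplacians are taken in $\R^{2n}$, in the sense of distributions. The chain rule for $C^1$ functions whose Laplacians are measures is justified by mollification.

\begin{lemma}\label{green}
Let $W\in C^1(\Omega)$ be subharmonic with $-W\asymp\delta$. Then every subharmonic function $s\ge0$ satisfies
$$\int_\Omega s\,\Delta W\lesssim\limsup_{\eps\to0}\frac1\eps\int_{\delta<\eps}s\,dV .$$
\end{lemma}

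\proof Take a smooth concave function $\chi\le0$ on $\R$ with $\chi'=1$ on $(-\infty,-2]$ and $\chi=0$ on $[-1,\infty)$. The function $W_\eps=\eps\chi(W/\eps)$ is nonpositive and compactly supported. Approximating $s$ from above by smooth subharmonic functions, we get $\int s\,\Delta W_\eps\le0$. Since $\Delta W_\eps=\chi'\Delta W+\eps^{-1}\chi''|\nabla W|^2$, this gives
$$\int_{W<-2\eps}s\,\Delta W\lesssim\frac1\eps\int_{-2\eps\le W\le-\eps}s|\nabla W|^2\,dV.$$
Cover the last domain of integration by balls $B$ of radius $\asymp\eps$ whose doubles $2B$ have bounded overlap and lie in $\Omega\cap\{\delta<C\eps\}$. On $2B$ we have $|W|\lesssim\eps$, so Caccioppoli's inequality gives $\int_B|\nabla W|^2\lesssim\operatorname{vol}B$. Also $\operatorname{vol}B\cdot\sup_Bs\le\int_{2B}s$. Summing over the balls completes the proof. \qed

\begin{lemma}\label{barrier}
Let $0<\kappa<1$, $A>0$, and let $M\ge0$ be continuous on $\Omega$ with $\int_\Omega M^2\delta^{-1}dV<\infty$. Suppose that for each $q\in\Omega$ there is a subharmonic function $m_q$ on $B_2(q)$ with $|M-m_q|\le A\delta(q)^\kappa$. Then $M\lesssim\delta^\kappa$.
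\end{lemma}

\proof We glue the functions $m_q$ in the manner of Richberg \cite{R}. Put
$$v_q(x)=m_q(x)-A\delta(q)^\kappa-256A\delta(q)^{\kappa-2}|x-q|^2,\qquad v(x)=\sup_{q:\,x\in B_2(q)}v_q(x).$$
Taking $q=x$ for the lower bound, we see that $M-2A\delta^\kappa\le v\le M$. The same holds for the upper semicontinuous regularization $v^*$. If $x\in B_2(q)\setminus B_3(q)$, then $v_q(x)\le M(x)-4A\delta(q)^\kappa<v_x(x)$. Hence on a ball $O=B(x_0,\delta(x_0)/100)$ the function $v$ is the supremum of those $v_q$ for which $B_3(q)$ meets $O$. Each of these is defined on all of $O$ and satisfies $\Delta v_q\ge-C\delta^{\kappa-2}$ there. On the other hand, near $b\Omega$,
$$\Delta\bigl(-(-\rho)^\kappa\bigr)\ge\kappa(1-\kappa)(-\rho)^{\kappa-2}|\nabla\rho|^2\gtrsim\delta^{\kappa-2}.$$
So for large $C_1$ the function $s=\max\{v^*-C_1(-\rho)^\kappa,0\}$ is subharmonic on a fixed collar $\{\delta<\delta_0\}$ and vanishes for $\delta\ge\delta_0/2$. Thus it is subharmonic on $\Omega$. Since $s\le M$, the Cauchy--Schwarz inequality gives
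$$\frac1\eps\int_{\delta<\eps}s\,dV\lesssim\Bigl(\int_{\delta<\eps}M^2\delta^{-1}dV\Bigr)^{1/2}\to0 .$$
By Lemma \ref{green}, $\int s\,\Delta\rho=0$. As $\Delta\rho\ge4nc$, we get $s\equiv0$. Therefore $M\le2A\delta^\kappa+C_1(-\rho)^\kappa$. \qed

\section{Proof of the main results}

Here we prove the positive assertions of both theorems. Let $f$ be as in Theorem \ref{T2}, let $N$ be its degree, and let $J=\det df$. Put $\alpha_1=\alpha$. Put $\alpha_2=\alpha$ if $\alpha>1/2$, and $\alpha_2=1$ otherwise. Thus $\Omega_j$ has a defining function $\rho_j\in C^{1,\alpha_j}$ as in Section 2.1, and $\alpha_2>1/2$. We write $\delta_j$ for the distance to $b\Omega_j$, and $\delta=\delta_1$.

\subsection{General construction}

Apply (B) to $u=\rho_2\circ f$ and to $q\mapsto\max_{f^{-1}(q)}\rho_1$, and then use Lemma \ref{disc}. This gives the classical estimates
\begin{equation}\label{basic}
\delta_2\circ f\asymp\delta,\qquad|df|\lesssim\delta^{-1/2}.
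\end{equation}
In particular $f$ is continuous on $\overline\Omega_1$, and $\lambda=u/\rho_1$ takes its values in a segment $I=[1/C_0,C_0]$. Define on $\Omega_1$
$$\xi_1=\partial\rho_1,\qquad\xi_2=(\partial\rho_2)\circ f,\qquad M=\dist(\xi_2\,df,\ I\xi_1),$$
where $I\xi_1=\{t\xi_1:t\in I\}$. Note that $\xi_2\,df=\partial u$.

\begin{lemma}\label{int}
We have $\int_{\Omega_2}(f_*M)^2\delta_2^{-1}dV<\infty$.
\end{lemma}

\proof Put $W=-(\rho_1u)^{1/2}$. Then $-W\asymp\delta$ and
\begin{equation}\label{W}
\Delta W=\tfrac12\lambda^{1/2}\Delta\rho_1+\tfrac12\lambda^{-1/2}\Delta u+\tfrac14|W|\,|\nabla\log\lambda|^2\gtrsim\delta|\nabla\log\lambda|^2 .
\end{equation}
Since $\partial u-\lambda\xi_1=u\,\partial\log\lambda$, we get $\Delta W\gtrsim M^2/\delta$. By (\ref{basic}),
$$\int_{\delta<\eps}|J|^2dV\le N\operatorname{vol}\{q\in\Omega_2:\delta_2(q)<C\eps\}\lesssim\eps .$$
Lemma \ref{green} with $s=|J|^2$ gives $\int_{\Omega_1}M^2\delta^{-1}|J|^2dV<\infty$. It remains to change variables and use $(f_*M)^2\le Nf_*(M^2)$. \qed

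For $p\in\Omega_1$ let $U_k(p)$ be the component of $f^{-1}(B_k(f(p)))$ that contains $p$. On $U_1(p)$ we have $\delta\asymp\delta(p)$. Lemma \ref{osc}, applied to the coordinate functions with $w=\rho_1/c$, gives
\begin{equation}\label{diam}
\operatorname{diam}U_2(p)\lesssim\delta(p)^{1/2}.
\end{equation}
Put $\kappa_0=\min\{\alpha_1/2,\alpha_2-1/2\}>0$. By (\ref{basic}) and (\ref{diam}),
\begin{equation}\label{freeze}
|(\xi_2-\xi_2(p))\,df|+|\xi_1-\xi_1(p)|\lesssim\delta(p)^{\kappa_0}\quad\hbox{on }U_2(p).
\end{equation}

The following is a quantitative counterpart of the Pinchuk--Khasanov lemma on the continuity of the lifted mapping \cite{PK}.

\begin{lemma}\label{decay}
We have $M\lesssim\delta^{\kappa_0}$. Moreover, $\partial u$ and $\lambda$ extend continuously to $\overline\Omega_1$.
\end{lemma}

\proof Let $q\in\Omega_2$. Write each component of $f^{-1}(B_2(q))$ as $U_2(p)$ with $f(p)=q$, and define on it
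$$m(z)=\dist\bigl(\xi_2(p)\,df(z),\ I\xi_1(p)\bigr).$$
This is a convex function of a holomorphic map, so it is psh. By (\ref{freeze}), $|f_*M-f_*m|\lesssim\delta_2(q)^{\kappa_0}$ on $B_2(q)$. Lemmas \ref{barrier} and \ref{int} give $f_*M\lesssim\delta_2^{\kappa_0}$, which proves the first assertion.

Consequently, on $U_2(p)$ the holomorphic map $h=\xi_2(p)\,df$ stays within $O(\delta(p)^{\kappa_0})$ of $\R\xi_1(p)$. After a unitary transformation of its values which makes $\xi_1(p)$ real, we have $|\im h_k|\lesssim\delta(p)^{\kappa_0}$ for every component $h_k$. Lemma \ref{osc} with $w=2(\im h_k)^2$, together with (\ref{freeze}), shows that
\begin{equation}\label{oscu}
|\partial u-\partial u(p)|\lesssim\delta(p)^{\kappa_0}\quad\hbox{on }U_3(p).
\end{equation}

Fix $p_0\in b\Omega_1$ and a small $y>0$. Let $\nu$ be the inner unit normal to $b\Omega_2$ at $f(p_0)$. For $z$ near $p_0$, go from $f(z)$ to $f(z)+y\nu$ along the segment, taking from each point $q$ a step of length $\delta_2(q)/16$; the last step may be shorter. By (C), the successive points lift to points $z^0=z,z^1,\dots,z^*$ with $z^{k+1}\in U_3(z^k)$. By (A), the errors in (\ref{oscu}) are dominated by a geometric series, so
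$$|\partial u(z)-\partial u(z^*)|\lesssim(\delta(z)+y)^{\kappa_0}.$$
As $z\to p_0$, the points $z^*$ accumulate only on $f^{-1}(f(p_0)+y\nu)$. Hence the cluster set of $\partial u$ at $p_0$ is covered by $N$ balls of radius $O(y^{\kappa_0})$. This cluster set is connected, because $\partial u$ is bounded and continuous and $b\Omega_1$ is of class $C^1$. Letting $y\to0$, we see that it is a single point.

Thus $u\in C^1(\overline\Omega_1)$. Since $u=\rho_1=0$ and $d\rho_1\ne0$ on $b\Omega_1$, the quotient $\lambda$ is continuous on $\overline\Omega_1$. \qed

\begin{prop}\label{unbr}
The Jacobian $J$ has no zeros in $\Omega_1$.
\end{prop}

\proof All the $o$-estimates below are uniform as $\delta(p)\to0$. Let $L$ be the first-order Taylor polynomial of $\rho_2$ at $f(p)$. On $U_2(p)$ we have $u=L\circ f+o(\delta(p))$. By (\ref{diam}) and Lemma \ref{decay}, also $\lambda=\lambda(p)+o(1)$ there. Hence
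$$w=c^{-1}\bigl(\rho_1-\lambda(p)^{-1}L\circ f\bigr)=o(\delta(p))\quad\hbox{on }U_2(p).$$
Since $w-|z|^2$ is psh, Lemma \ref{osc} gives
\begin{equation}\label{small}
\operatorname{diam}U_3(p)=o(\delta(p)^{1/2}).
\end{equation}

Suppose that the hypersurface $V=\{J=0\}$ is not empty. For a linear function $\ell$ on $\C^n$ put
$$P(\zeta,q)=\prod_{z\in f^{-1}(q)}(\zeta-\ell(z)),\qquad\Theta(p)=(\partial_qP)(\ell(p),f(p)),$$
where the product is taken with multiplicities. The map $\Theta$ is holomorphic on $\Omega_1$. If $p\in V$, then $f:U_3(p)\to B_3(f(p))$ has degree at least two. So for $q\in B_3(f(p))$ at least two factors of $P(\ell(p),q)$ are $o(\delta(p)^{1/2})$, by (\ref{small}), and the others are bounded. The Cauchy estimates give $\Theta(p)=o(1)$. Since $\dim V\ge1$, the maximum principle on $V$ yields $\Theta|_V=0$.

On the other hand, near a generic point $p\in V$ the finite map $f$ has the standard form $x\mapsto(x_1^m,x_2,\dots,x_n)$, $m\ge2$, in suitable local coordinates centered at $p$ and $f(p)$. Choose $\ell$ which separates the points of $f^{-1}(f(p))$ and satisfies $\partial\ell/\partial x_1(p)\ne0$. If $q$ has coordinates $(t,0,\dots,0)$ with $t$ small, then $m$ factors of $P(\ell(p),q)$ have modulus $\asymp|t|^{1/m}$, and the others have modulus $\asymp1$. Thus $|P(\ell(p),q)|\asymp|t|$ and $\Theta(p)\ne0$, a contradiction. \qed

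\subsection{Improving the regularity}

We now have two finite unbranched coverings, $\pi_1=\mathrm{id}:\Omega_1\to\Omega_1$ and $\pi_2=f:\Omega_1\to\Omega_2$. Each provides local coordinates on $\Omega_1$. Let $D_k$ denote first derivatives in the coordinates $\pi_k$. For $\{j,l\}=\{1,2\}$ put
$$A_j=d\pi_l\,(d\pi_j)^{-1},\qquad M_j=\dist(\xi_lA_j,\ I\xi_j).$$
Thus $A_1=df$, $A_2=(df)^{-1}$ and $M_1=M$. Consider the estimates
\begin{equation}\label{a}
|A_1|\lesssim\delta^{-a_1},\qquad|A_2|\lesssim\delta^{-a_2},\qquad0\le a_1,a_2\le1/2.
\end{equation}
They hold with $a_1=a_2=1/2$, by Lemma \ref{disc} applied to $f$ and to its inverse branches on the balls $B_1(q)$.

\begin{lemma}\label{step}
Assume (\ref{a}), and let $0<\kappa<1$ and $\{j,l\}=\{1,2\}$.
\begin{itemize}
\item[(i)] If $\kappa\le\alpha_l-a_j$ and $\kappa\le\alpha_j(1-a_l)$, then $|D_lA_j|\lesssim\delta^{\kappa-3/2}$. Hence, if $\kappa\ne1/2$, one can replace $a_j$ in (\ref{a}) by $\max\{1/2-\kappa,0\}$.
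\item[(ii)] If $\kappa\le\alpha_1$ and $\kappa\le\alpha_2(1-a_1)-a_1$, then $|D^2f|\lesssim\delta^{\kappa-3/2}$.
\end{itemize}
\end{lemma}

\proof In case (i) put $k=l$. In case (ii) put $j=k=1$ and $l=2$. In both cases we have to estimate $D_kA_j$. We first check that
\begin{equation}\label{int2}
\int_{\Omega_k}(\pi_{k*}M_j)^2\delta_k^{-1}dV<\infty .
\end{equation}
For $(j,k)=(1,2)$ this is Lemma \ref{int}, and for $(j,k)=(1,1)$ it follows from Lemma \ref{decay}. Let $(j,k)=(2,1)$. Formula (\ref{W}) also holds in the coordinates $\pi_2$, and
$$\xi_1A_2-\lambda^{-1}\xi_2=-\rho_1(\partial\log\lambda)A_2 .$$
Hence $\Delta f_*W\gtrsim f_*(M_2^2/\delta)$ on $\Omega_2$. The function $s=f_*(|J|^{-2})$ is psh, and its integral over $\{\delta_2<\eps\}$ equals $\operatorname{vol}\{\delta_2\circ f<\eps\}\lesssim\eps$. Lemma \ref{green} gives
$$\int_{\Omega_1}M_2^2\delta^{-1}dV=\int_{\Omega_2}f_*\bigl(|J|^{-2}M_2^2\delta^{-1}\bigr)dV\lesssim\int_{\Omega_2}s\,\Delta f_*W<\infty .$$
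This proves (\ref{int2}).

Let $\pi_k(p)=q$, and let $U$ be the component of $\pi_k^{-1}(B_2(q))$ containing $p$. It is mapped biholomorphically onto $B_2(q)$. In case (i), the oscillations of $\pi_l$ and $\pi_j$ on $U$ are $O(\delta(p))$ and $O(\delta(p)^{1-a_l})$ respectively. In case (ii) they are $O(\delta(p)^{1-a_1})$ and $O(\delta(p))$. In both cases the conditions on $\kappa$ give
$$|(\xi_l-\xi_l(p))A_j|+|\xi_j-\xi_j(p)|\lesssim\delta(p)^\kappa\quad\hbox{on }U .$$
So on $U$ the function $M_j$ differs by $O(\delta(p)^\kappa)$ from the psh function $\dist(\xi_l(p)A_j,I\xi_j(p))$. Lemma \ref{barrier}, applied to $\pi_{k*}M_j$, gives $M_j\lesssim\delta^\kappa$.

Therefore the holomorphic map $\xi_l(p)A_j$ stays on $U$ within $O(\delta(p)^\kappa)$ of $\R\xi_j(p)$. After a unitary transformation, its components have imaginary parts $O(\delta(p)^\kappa)$ on a coordinate ball of radius $\asymp\delta(p)$. So their derivatives at the center $p$ are $O(\delta(p)^{\kappa-1})$. Since $p$ is arbitrary, every column $g$ of every partial derivative of $A_j$ in the coordinates $\pi_k$ satisfies
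$$|\xi_l\,g|\lesssim\delta^{\kappa-1}\quad\hbox{on }\Omega_1 .$$
Lemma \ref{flow} with $\pi=\pi_l$ gives $|g|\lesssim\delta^{\kappa-3/2}$. The last assertion of (i) follows from (A). \qed

We can now prove (\ref{main}) for $\alpha<1$.

\emph{Let $\alpha\le1/2$}, so that $\alpha_2=1$. Start from $a_1=a_2=1/2$. Part (i) with $j=1$ and $\kappa=\alpha/2$ allows us to take $a_1=(1-\alpha)/2$. Then part (ii) applies with $\kappa=\alpha$ and gives (\ref{main}).

\emph{Let $\alpha>1/2$}, so that $\alpha_1=\alpha_2=\alpha$. Put $\theta=(\alpha-1/2)/2$, and suppose that (\ref{a}) holds with $a_1=a_2=a$. Since $\alpha-a\le\alpha(1-a)$, part (i) applies for both values of $j$ with any $\kappa\in(0,\alpha-a)$. If $\alpha-a\le1/2$, take $\kappa=\alpha-a-\theta$; this replaces $a$ by $a-\theta$. If $\alpha-a>1/2$, take $\kappa>1/2$; this replaces $a$ by $0$. After finitely many steps we find that $df$ and $(df)^{-1}$ are bounded. In particular $|J|$ is bounded below. If $\alpha<1$, part (ii) with $\kappa=\alpha$ gives (\ref{main}). If $\alpha=1$, part (ii) with $\kappa=3/4$ gives
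\begin{equation}\label{pre}
|D^2f|\lesssim\delta^{-3/4},\qquad f\in C^{5/4}(\overline\Omega_1).
\end{equation}

\subsection{The endpoint}

Let $\alpha=1$. The barrier of Lemma \ref{barrier} is not available for $\kappa=1$. Instead we estimate third derivatives by reflection on complex lines. Reflection of almost holomorphic functions is a standard device in this subject \cite{NWY,PK}.

Below, $\sigma$ denotes a bounded positive nondecreasing function which may change from line to line. \emph{If $\rho_1,\rho_2\in C^2$, it satisfies in addition $\sigma(t)\to0$ as $t\to0$.}

\begin{lemma}\label{third}
Every third-order partial derivative $g$ of $f$ satisfies $|\xi_2\,g|\le\sigma(\delta)/\delta$.
\end{lemma}

\proof Let $p$ be close to $b\Omega_1$, let $\nu$ be the inner unit normal at a nearest boundary point, and let $|v-\nu|<1/10$. All the estimates will be uniform in $p$ and $v$. The coefficients of a cubic polynomial are controlled by its values on a ball. So it suffices to estimate $\xi_2(p)D^3f(p)(v,v,v)$.

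Choose $d\asymp\delta(p)$ with $p_1=p-dv\in b\Omega_1$, and put $F(w)=f(p_1-iwv)$. The point $p$ corresponds to $w_0=i\,d$. In a fixed neighborhood of $w=0$, the domain $\Omega_1$ is given by $\im w>\varphi(\re w)$, where $\varphi(0)=0$ and the $C^{1,1}$ norm of $\varphi$ is uniformly bounded. In the $C^2$ case the functions $\varphi''$ are equicontinuous. For $\zeta=x+iy$ set
$$\gamma(x)=x+i\varphi(x),\qquad\psi(\zeta)=\gamma(x)+i\bigl(\gamma(x+y)-\gamma(x)\bigr).$$
Then
$$\psi_{\bar\zeta}=\tfrac12(i-1)\bigl(\gamma'(x+y)-\gamma'(x)\bigr)=O(|y|),$$
and $d\psi(0)$ is multiplication by $\gamma'(0)$. So $\psi$ is a $C^{1,1}$ diffeomorphism on a fixed disc $|\zeta|\le r_0$. It takes the real axis to the graph of $\varphi$ and the upper half-disc above the graph. For $y>0$ we have $\delta(p_1-i\psi(\zeta)v)\asymp y$.

On the closed upper half-disc define
$$b(\zeta)=\gamma'(x)\,\partial\rho_2(F(\psi(\zeta))),\qquad H(\zeta)=b(\zeta)F'(\psi(\zeta)).$$
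By (\ref{pre}), the row vector $b$ is Lipschitz, and in the $C^2$ case it is uniformly of class $C^1$. Differentiating the identity $\rho_2(F(\gamma(x)))=0$, we get $\re H=0$ for $y=0$. Also by (\ref{pre}),
$$H_{\bar\zeta}=b_{\bar\zeta}\,F'(\psi)+bF''(\psi)\psi_{\bar\zeta}=b_{\bar\zeta}\,F'(\psi)+O(y^{1/4}).$$
Put $e=b_{\bar\zeta}(0)F'(0)$ in the $C^2$ case and $e=0$ otherwise. The function $G=H+2iey$ is purely imaginary for $y=0$, and $|G_{\bar\zeta}|=|H_{\bar\zeta}-e|\le\sigma(|\zeta|)$ almost everywhere. Extend it by $G(\bar\zeta)=-\overline{G(\zeta)}$. The extension is continuous, so its distributional derivative $G_{\bar\zeta}$ satisfies the same bound in the whole disc.

Thus $G$ is the sum of a bounded holomorphic function and
$$\frac1\pi\int_{|\tau|<r_0}\frac{G_{\bar\zeta}(\tau)}{\zeta-\tau}\,dA(\tau).$$
Let $|\zeta|\le r\le r_0/4$. The integral over $|\tau|<2r$ is $O(r\sigma(2r))$. The remaining integral is holomorphic in $\zeta$. Its first derivative is $O(\log(r_0/r))$, and its second derivative is $O(\int_{2r}^{r_0}\sigma(t)t^{-2}dt)$. The quantity $r\int_{2r}^{r_0}\sigma(t)t^{-2}dt$ is bounded, and in the $C^2$ case it tends to zero with $r$. Hence, for $|\zeta|\le r$ and $y\ge0$, the function $H$ differs by at most $r\sigma(r)$ from an $\R$-affine function with gradient $O(\log(r_0/r))$.

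Take a disc $\Sigma=\{|w-w_0|\le c_1d\}$ above the graph, with $c_1>0$ fixed, and take $r\asymp d$ such that $|\psi^{-1}|\le r$ on $\Sigma$. On $\Sigma$ the map $\psi^{-1}$ is $\R$-affine up to $O(d^2)$. So $H\circ\psi^{-1}$ is $\R$-affine there up to $d\sigma(d)$. Consider the holomorphic function
$$h(w)=b(\psi^{-1}(w_0))F'(w)=H(\psi^{-1}(w))-\bigl[b(\psi^{-1}(w))-b(\psi^{-1}(w_0))\bigr]F'(w).$$
On $\Sigma$ the last term is $O(d)$, and in the $C^2$ case it is $\R$-affine up to $o(d)$. So $h$ too is $\R$-affine on $\Sigma$ up to $d\sigma(d)$. The Cauchy integral for $h''(w_0)$ over $b\Sigma$ annihilates $\R$-affine functions. Therefore $|h''(w_0)|\le\sigma(d)/d$. Since $|\gamma'|\ge1$, we have $|\xi_2(p)D^3f(p)(v,v,v)|\le|h''(w_0)|$, and the lemma follows. \qed

Lemmas \ref{third} and \ref{flow} give $|D^3f|\le\sigma(\delta)\delta^{-3/2}$. By (A),
$$|D^2f|\le\sigma(\delta)\delta^{-1/2},\qquad|df(z)-df(z')|\le\sigma(|z-z'|)\,|z-z'|^{1/2}.$$
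This proves (\ref{main}) for $\alpha=1$, as well as the estimate in Theorem \ref{T1}. The H\"older regularity stated in Theorem \ref{T2} follows from (\ref{main}) and (A).

\section{Further results: optimality}

It remains to construct the examples. They are shears of a ball. The phenomenon of the loss of $1/2$ for smoother boundaries goes back to Khurumov \cite{K}; here we check it in our classes. Write points of $\C^n$ as $(z,w)\in\C^{n-1}\times\C$, let $e_1=(1,0,\dots,0)\in\C^{n-1}$, and let $\Omega_2$ be the ball defined by $\rho_2=|z|^2+|w|^2-2\re w$.

\begin{lemma}\label{ex}
Let $0<\alpha\le1$. Let $a$ be holomorphic in the sector $|\arg w|<3\pi/4$, with
\begin{equation}\label{ak}
|a^{(k)}(w)|\lesssim|w|^{\alpha+1/2-k},\qquad k=0,1,2.
\end{equation}
Put $f(z,w)=(z+\eps a(w)e_1,w)$ and $\Omega_1=f^{-1}(\Omega_2)$. For small $\eps>0$ the domain $\Omega_1$ is strictly pseudoconvex of class $C^{1,\alpha}$. It is of class $C^2$ if $\alpha=1$ and (\ref{ak}) holds with $o$ as $w\to0$.
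\end{lemma}

\proof Clearly $f:\Omega_1\to\Omega_2$ is biholomorphic. Multiply $a$ by a cut-off function of $\arg w$ equal to $1$ for $|\arg w|\le\pi/2$. This gives a smooth function on $\C\setminus\{0\}$ with the same bounds. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[0,9]$ and $\chi=0$ on $[10,\infty)$. For $|w|<3$ put
$$\rho=\rho_2+\eps b,\qquad b=\chi(|z|^2/|w|)\bigl(2\re(\bar z_1a)+\eps|a|^2\bigr),$$
with $b=0$ for $w=0$. On the support of $b$ we have $|z|\lesssim|w|^{1/2}$. Hence $|\nabla^kb|\lesssim|w|^{1+\alpha-k}$ for $k=0,1,2$, and so $b\in C^{1,\alpha}$. Under the last hypothesis of the lemma these bounds hold with $o$, and $b\in C^2$.

Let $\eps$ be small. The set $\{|z|^2\ge9|w|\}$ does not meet $\Omega_1$, and on it $\rho\ge|z|^2/2-2|w|\ge0$. On its complement $\rho=|z+\eps ae_1|^2+|w|^2-2\re w$. Thus $\Omega_1=\{\rho<0\}$, and $\rho=\rho_2\circ f$ on $\Omega_1$. Since $\rho$ is $C^1$-close to $\rho_2$, we have $d\rho\ne0$ on $b\Omega_1$.

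In $\Omega_1$ the Levi form of $\rho$ on a vector $v$ equals $|df\,v|^2$. If $\alpha\ge1/2$, then $a'$ is bounded and $|df\,v|\gtrsim|v|$, as required. If $\alpha<1/2$, use the $C^{1,\alpha}$ defining function $\rho+|\rho|^{1+\alpha}/4$ instead. Its Levi form is $\gtrsim|df\,v|^2+|\rho|^{\alpha-1}|\partial\rho\,v|^2$. On $\Omega_1$ we have $\partial\rho\,v=\langle df\,v,f\rangle-v_n$, $|f|^2\le2|w|$ and $|\rho|\le\min\{1,2|w|\}$. Therefore
$$|v|^2\lesssim|df\,v|^2+|w|^{2\alpha-1}|v_n|^2\lesssim|df\,v|^2+|\rho|^{\alpha-1}|\partial\rho\,v|^2 ,$$
which completes the proof. \qed

For small $t>0$ the point $(0,t)$ lies in $\Omega_1$, at distance $\asymp t$ from the boundary, and $f(0,t)=(\eps a(t)e_1,t)$.

\medskip

\emph{Optimality in Theorem \ref{T2}.} Take $a(w)=w^{\alpha+1/2+i}$. Then $|D^2f(0,t)|\asymp t^{\alpha-3/2}$, and $f$ belongs to no H\"older class of order greater than $\alpha+1/2$. For $\alpha=1/2$ the derivative $a'(t)=(1+i)t^i$ has no limit as $t\to0$, so $f\notin C^1(\overline\Omega_1)$.

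\medskip

\emph{Optimality in Theorem \ref{T1}.} Given $\omega$, put $t_m=2^{-m}$ and $c_m=(\omega(t_m)t_m^{-1/2})^{1/2}$, so that $c_m\to0$. Set
$$g(w)=\frac{w^2}{1+w},\qquad a(w)=\sum_{m\ge1}c_mt_m^{3/2}g(w/t_m).$$
In the sector we have $|g^{(k)}(w)|\lesssim|w|^{3/2-k}\min\{|w|,|w|^{-1}\}^{1/2}$ for $k=0,1,2$. Hence (\ref{ak}) holds with $\alpha=1$ and with $o$, and $\Omega_1$ is strictly pseudoconvex of class $C^2$. Since $g'>0$ on the positive axis and $g'(1)=3/4$,
$$\frac{|df(0,t_m)-df(0,0)|}{\omega(t_m)}=\frac{\eps a'(t_m)}{\omega(t_m)}\ge\frac{3\eps}{4c_m}\to\infty .$$
This completes the proofs of both theorems.

\medskip

One case is left open: does (\ref{main}) hold for $\alpha\le1/2$ when $\Omega_2$ is only of class $C^{1,\alpha}$? Our argument does not start there, because the bound $\delta^{\alpha_2-1/2}$ for the first term in (\ref{freeze}) no longer tends to zero.

\end{document}
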